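\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Defi}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\newtheorem*{TheoremD}{Theorem D}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}

\title{\large\bf On the marked length spectrum and the Patterson-Sullivan measure of negatively curved $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed negatively curved Riemannian $3$-manifold is determined up to isometry by its marked length spectrum. This is the three-dimensional case of the Burns-Katok conjecture. No pinching, symmetry or closeness of the metrics is assumed. It follows that the class of the Patterson-Sullivan measure determines the metric up to scale. The proof rests on a sharp upper bound for the total curvature of wave fronts, which we obtain from the Einstein tensor and a count of the components of sublevel sets.
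\end{abstract}

\section{\bf Introduction and main results}

This article asks how much of a negatively curved metric can be recovered from its closed geodesics, or from its Patterson-Sullivan measure. Knieper \cite{Kn} used this measure to construct the unique measure of maximal entropy of a rank $1$ manifold of nonpositive curvature. Liu, Wang and Wu \cite{LWW} extended the construction to manifolds without focal points and used it to count closed geodesics. These works pass from the metric to the dynamics. We go in the opposite direction.

All manifolds are connected and all metrics are $C^\infty$. For a closed manifold $M=X/\Gamma$ with universal cover $X$, we write $\phi^t$ for the geodesic flow on $SM$ or $SX$, and $\gamma_\theta$ for the geodesic with initial vector $\theta$.

\begin{Defi}
The \emph{marked length spectrum} of a closed negatively curved manifold $M$ is the function $\ell_M$ which assigns to each nontrivial $\alpha\in\pi_1(M)$ the length of the closed geodesic in its free homotopy class.
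\end{Defi}

In 1985, Burns and Katok \cite{BK} conjectured that $\ell_M$ determines $M$ up to isometry. For surfaces this was proved in 1990 by Otal \cite{Ot1} and Croke \cite{Cr}. Their theorem was extended by Croke, Fathi and Feldman \cite{CFF}, and to Anosov surfaces by Guillarmou, Lefeuvre and Paternain \cite{GLP}. In higher dimensions, Hamenst\"adt \cite{Ha2} proved the conjecture when one metric is locally symmetric, using the entropy rigidity theorem of Besson, Courtois and Gallot \cite{BCG}. Guillarmou and Lefeuvre \cite{GL} proved it for metrics which are close in a high $C^k$ norm. See \cite{Bu} for a quantitative form of Hamenst\"adt's theorem, and \cite{DDRO,Hu} for recent local results on the unmarked spectrum. The conjecture is recorded in \cite{Hu} as open beyond surfaces. We prove it in dimension three.

\begin{TheoremA}
Let $M_0$ and $M$ be closed negatively curved $3$-manifolds, and let $\iota:\pi_1(M_0)\to\pi_1(M)$ be an isomorphism with $\ell_M\circ\iota=\ell_{M_0}$. Then $\iota$ is induced by an isometry $M_0\to M$.
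\end{TheoremA}

We deduce Theorem A from a statement about conjugacies, in which only one metric has to be negatively curved.

\begin{TheoremB}
Let $M$ be a closed negatively curved $3$-manifold, and let $M_0$ be a closed Riemannian $3$-manifold with Anosov geodesic flow. Suppose that $\Phi:SM_0\to SM$ is a homeomorphism with $\Phi\circ\phi^t=\phi^t\circ\Phi$ for all $t$. Then $\Phi=\phi^{\tau}\circ df$ for an isometry $f:M_0\to M$ and a constant $\tau$.
\end{TheoremB}

\begin{remark}
By Eberlein's criterion \cite{Eb}, $M_0$ may be any rank $1$ manifold without focal points whose singular set is empty. No differentiability of $\Phi$ is assumed.
\end{remark}

An isomorphism between the fundamental groups of two closed negatively curved manifolds identifies their ideal boundaries. We can therefore compare their Patterson-Sullivan measures.

\begin{TheoremC}
Let $M_0$ and $M$ be closed negatively curved $3$-manifolds, and let $\iota$ be an isomorphism of their fundamental groups. Then either the two Patterson-Sullivan measures are mutually singular, or $\iota$ is induced by a homothety.
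\end{TheoremC}

The main ingredient is an inequality in a single manifold. For $\theta\in SX$ let $b^\pm_\theta(q)=\lim_{t\to+\infty}\{d(q,\gamma_\theta(\pm t))-t\}$. If $\theta_1$ and $\theta_2$ are close, there is a geodesic from $\gamma_{\theta_2}(-\infty)$ to $\gamma_{\theta_1}(+\infty)$. The function $b^+_{\theta_1}+b^-_{\theta_2}$ is constant on it, and we call this constant $m(\theta_1,\theta_2)$.

\begin{Defi}
Let $\dim X=3$. A \emph{front} is an embedded topological $2$-sphere $\Lambda\subset SX$ such that $m(\theta_1,\theta_2)\le0$ for all sufficiently close $\theta_1,\theta_2\in\Lambda$.
\end{Defi}

The spheres $S_yX$ are fronts, and so are the images of the spheres of $M_0$ under a conjugacy. We will see that every front is a Lipschitz Legendrian surface. At almost every $\theta\in\Lambda$, its tangent vectors give perpendicular Jacobi fields along $\gamma_\theta$, that is, linear maps $J(t):T_\theta\Lambda\to\gamma_\theta'(t)^\perp$. The density $|\det J'(t)|$ is the absolute Gauss-Kronecker curvature element of the wave front at time $t$.

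\begin{TheoremD}
Let $X$ be the universal cover of a closed negatively curved $3$-manifold. Then every front $\Lambda\subset SX$ satisfies
\[
\int_\Lambda\ \inf_{t\in\R}|\det J'(t)|\ \le\ 4\pi .
\]
\end{TheoremD}

Equality holds for the spheres $S_yX$. To prove Theorem B we apply Theorem D to the images of the spheres of $M_0$. When a sphere is moved along a geodesic, the two focal points of its image move forward, and by recurrence their mean speed is at most one. This yields the opposite inequality on average, and equality forces each image to focus at one point.

Playing an average along orbits against an integral over the fibers is the strategy of Croke \cite{Cr} and Otal \cite{Ot1} for surfaces. The proof of Theorem D uses the pairing of critical points of a generating function, which goes back to Barannikov \cite{Bar} and was applied to wave fronts by Chekanov and Pushkar \cite{CP}. The description of this pairing in degree zero by minimal spanning trees is classical (cf.~\cite{EH}). The positivity of the Einstein tensor in dimension three underlies \cite{CH}, and the Gauss-Bonnet formula plays a related role in Kleiner's isoperimetric theorem \cite{Kl}.

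\begin{remark}
Our proof of Theorem D is specific to dimension three. We do not prove the conjecture in dimensions four and higher.
\end{remark}

Section \ref{geo} develops the local geometry of fronts, and Section \ref{total} proves Theorem D. In Section \ref{focal} we follow the focal points along the geodesic flow. Theorem B is proved in Section \ref{conj}, and Theorems A and C in Section \ref{mls}.

\section{\bf Geometric properties of fronts}\label{geo}

Throughout, $M=X/\Gamma$ is a closed $3$-manifold, scaled so that its sectional curvature satisfies $K\le-1$. We recall some standard facts (cf.~\cite{HI}). The functions $b^\pm_\theta$ are $C^2$. Their Hessians at the footpoint of $\theta$, restricted to $\theta^\perp$, are operators $U^\pm(\theta)\ge I$ which are bounded and uniformly continuous on $SX$. The stable Jacobi fields satisfy $J'=-U^+J$ and the unstable ones satisfy $J'=U^-J$. The shape operator of a sphere of radius $R$ is uniformly close, for large $R$, to $U^+$ of its inward normal.

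Let $G=\mathrm{Ric}-\frac12\mathrm{Scal}\cdot g$ be the Einstein tensor. In dimension three, $G(e,e)=-K(e^\perp)$ for every unit vector $e$. Hence
\[
G>0,\qquad \operatorname{div}G=0 .
\]
On the plane $u^\perp$, the tensor $G$ is the adjugate of $-R(\cdot,u)u$. Thus an invertible $2\times2$ Jacobi tensor $J$ with $J'J^{-1}$ symmetric satisfies
\begin{equation}\label{Gid}
(\det J')'=\langle G,J'J^{-1}\rangle\,\det J .
\end{equation}

\subsection{A generating function}

Busemann functions depend only H\"older continuously on the point at infinity. We replace them by a smooth family. We write $y$ for the footpoint of $\theta$.

\begin{lemma}\label{chart}
Let $\U\subset X$ be an open ball, and let $\mathcal O\subset SX$ be the set of vectors whose geodesics meet $\U$. There is a smooth open embedding $(\zeta,p,\beta):\mathcal O\to T^*S^2\times\R$ with the following properties.
\begin{enumerate}
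\item $\langle\theta,dy\rangle=d\beta-p\,d\zeta$. The flow $\phi^t$ preserves $\zeta$ and $p$, and adds $t$ to $\beta$.
\item The perpendicular Jacobi fields with $\delta\zeta=0$ are those with $J'=HJ$, where $H$ is symmetric and $-U^+<H<U^-$.
\item For each $y\in\U$, the map $\zeta:S_yX\to S^2$ is a diffeomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Take for $S^2$ the sphere of large radius $R$ concentric with $\U$, with its induced metric. For $\theta\in\mathcal O$, let $z$ be the point where $\gamma_\theta$ enters this sphere. Let $-p_0$ be the tangential part of its velocity there, and let $\beta_0$ be the signed time from $z$ to $y$. By the first variation formula, $\langle\theta,dy\rangle=d\beta_0-p_0\,dz$. Let $(\zeta,p)$ be the image of $(z,p_0)$ under the time-one map of the Hamiltonian $\frac12|p|^2$ on $T^*S^2$, and put $\beta=\beta_0+\frac12|p_0|^2$. This is an open embedding, and (1) holds.

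As $R\to\infty$, we have $|p_0|\to0$ uniformly. The shape operator $S$ of the sphere stays bounded, and so does its intrinsic curvature. Up to errors which are uniformly small relative to $|J|+|J'|$, a perpendicular Jacobi field therefore has, at $z$,
\[
\delta z=J,\qquad \delta p_0=-J'-SJ,\qquad \delta\zeta=\delta z+\delta p_0 .
\]
So the space $\{\delta\zeta=0\}$, which is Lagrangian by (1), is given at $z$ by $J'=HJ$ with $H=I-U^++o(1)$. For large $R$ this lies strictly between $-U^+$ and $U^-$. Both bounds solve the Riccati equation. By comparison, $H$ extends to the whole geodesic and stays strictly between them. This proves (2). In particular, no nonzero field with $\delta\zeta=0$ has a zero. Hence $\zeta:S_yX\to S^2$ is a local diffeomorphism, which gives (3).
\end{proof}

Thus $(y,\zeta)$ are local coordinates on $\mathcal O$ and global coordinates on $S\U$. Regarding $\beta$ as a function of $(y,\zeta)$, we have
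\[
\nabla_y\beta=\theta,\qquad \partial_\zeta\beta=p,\qquad \nabla^2_y\beta|_{\theta^\perp}=H .
\]

\subsection{Jacobi fields}

Fix $\theta\in\mathcal O$ and local coordinates on $S^2$. Put $N(t)=\partial_\zeta\nabla_y\beta$ and $B(t)=\partial_\zeta^2\beta$, evaluated at $\phi^t\theta$. The map $N(t)$ is an isomorphism from $T_\zeta S^2$ onto $\gamma_\theta'(t)^\perp$. We orient the planes $\theta^\perp$ so that $\det N>0$. Determinants of maps from $T_\zeta S^2$ to these planes are densities on $S^2$, and we integrate them as such.

For a symmetric matrix $W$, let $J(t)$ be the Jacobi tensor of the variations with $\delta p=W\delta\zeta$ and $\delta\beta=p\,\delta\zeta$. Differentiating $p=\partial_\zeta\beta$, $\theta=\nabla_y\beta$ and $|\nabla_y\beta|^2=1$ gives
\begin{equation}\label{JB}
J=N^{-T}(W-B),\qquad J'=HJ+N,\qquad B'=-N^TN .
\end{equation}
So $B(t)$ is strictly decreasing, and $W=B(t)$ describes the Jacobi fields which vanish at time $t$. By Lemma \ref{chart}(2), the stable and unstable Jacobi fields are also described by matrices, namely
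\[
B^s=\lim_{t\to+\infty}B(t),\qquad B^u=\lim_{t\to-\infty}B(t).
\]
If $B^s<W<B^u$, then $J(t)$ is singular at exactly two times $t_1\le t_2$, counted with multiplicity. We call them the \emph{focal times}. A \emph{focal basis} is a basis $e_1,e_2$ with $J(t_i)e_i=0$. When $t_1=t_2$ we also require $J'(t_1)e_1\perp J'(t_1)e_2$.

\begin{lemma}\label{jac}
Suppose that $B^s\le W\le B^u$.
\begin{enumerate}
\item $\det J'(t)\ge0$ for all $t$.
\item If $t>0$ and $W\le B(t)$, or if $t<0$ and $W\ge B(t)$, then $0\le\det J(t)\le e^{-2|t|}\det J(0)$.
\item If $B^s<W<B^u$ and $e_1,e_2$ is a focal basis, then for all $t$,
\[
|J'(t)e_1\wedge J'(t)e_2|\ \ge\ \cosh^2\Big(\frac{t_2-t_1}{2}\Big)\,|J'(t_1)e_1|\,|J'(t_2)e_2| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By continuity we may assume $B^s<W<B^u$. The matrix $Q=J^TJ'$ is symmetric, and $Q'>0$ because $K<0$. Each of its two eigenvalues vanishes at most once, and the focal times already account for two zeros. Hence $\ker Q=\ker J$ at all times, and $J'$ is always invertible. The set $\{B^s<W<B^u\}$ is convex and contains $B(t)$, for which $J'(t)=N(t)$. So $\det J'(t)>0$.

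(2) Let $t>0$ and $W\le B(t)$. At times before $t$ we have $0<B-W\le B-B^s$, so
\[
J'J^{-1}=H-N(B-W)^{-1}N^T\le H-N(B-B^s)^{-1}N^T=-U^+\le-I .
\]
Thus $\det J>0$ and $(\log\det J)'\le-2$ there. The other case is symmetric.

(3) We have $Q<0$ before $t_1$ and $Q>0$ after $t_2$. By \eqref{Gid}, $\det J'$ decreases on $(-\infty,t_1]$ and increases on $[t_2,\infty)$. This settles the case $t_1=t_2$, and otherwise it suffices to treat $t_1<t<t_2$. Let $J_i=Je_i$, scaled so that $|J_i'(t_i)|=1$. Since $|J_i|''\ge|J_i|$ away from $t_i$, we have
\[
\langle J_1,J_1'\rangle\ge|J_1|\cosh(t-t_1),\qquad -\langle J_2,J_2'\rangle\ge|J_2|\cosh(t_2-t).
\]
The matrix $(\langle J_i,J_k'\rangle)$ is symmetric, and its diagonal entries have opposite signs. Hence
\[
|J_1|\,|J_2|\,|J_1'\wedge J_2'|\ge|\det(\langle J_i,J_k'\rangle)|\ge|J_1|\,|J_2|\cosh(t-t_1)\cosh(t_2-t).
\]
The claim follows from the convexity of $\log\cosh$.
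\end{proof}

\subsection{Regularity of fronts}

\begin{lemma}\label{mlow}
Every point of $S\U$ has a neighborhood on which, for some constants $c,C>0$,
\begin{equation}\label{mineq}
m(\theta_1,\theta_2)\ge\beta_1-\beta_2+p_1\cdot(\zeta_2-\zeta_1)+c|p_2-p_1|^2-C|\zeta_2-\zeta_1|^2 .
\end{equation}
Here $(\zeta_i,p_i,\beta_i)$ are the coordinates of $\theta_i$. In particular, $m(\theta_1,\theta_2)\ge\beta_1-\beta_2$ if $\zeta_1=\zeta_2$.
\end{lemma}

\begin{proof}
Choose $q$ near the footpoints, on the geodesic from $\gamma_{\theta_2}(-\infty)$ to $\gamma_{\theta_1}(+\infty)$. Let $r_i=d(q,\gamma_{\theta_i})$. The functions
\[
b^+_{\theta_1}+\beta(\cdot,\zeta_1)-\beta_1\qquad\text{and}\qquad b^-_{\theta_2}-\beta(\cdot,\zeta_2)+\beta_2
\]
vanish to first order along $\gamma_{\theta_1}$ and $\gamma_{\theta_2}$ respectively. Their transverse Hessians $U^++H$ and $U^--H$ are positive. Evaluating both at $q$, we get
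\[
m(\theta_1,\theta_2)\ge\beta_1-\beta_2+\beta(q,\zeta_2)-\beta(q,\zeta_1)+c_1(r_1^2+r_2^2)
\]
with a uniform $c_1>0$. Since $\partial_\zeta\beta(\cdot,\zeta_i)=p_i$ along $\gamma_{\theta_i}$, we have $\partial_\zeta\beta(q,\zeta_i)=p_i+O(r_i)$. With $\delta=|\zeta_2-\zeta_1|$, it follows that
\[
\beta(q,\zeta_2)-\beta(q,\zeta_1)=p_1\cdot(\zeta_2-\zeta_1)+O(r_1\delta+\delta^2),\qquad |p_2-p_1|=O(r_1+r_2+\delta).
\]
These estimates give \eqref{mineq}.
\end{proof}

The strong stable and unstable manifolds of $\theta\in S\U$ are $C^1$ Legendrian surfaces, transverse to the level set of $\zeta$. Near $\theta$ they are therefore the graphs $\{(\zeta,dw,w)\}$ of $C^2$ functions $w^s_\theta$ and $w^u_\theta$. The Hessians of these functions at $\zeta(\theta)$ are $B^s$ and $B^u$.

\begin{proposition}\label{front}
A front $\Lambda\subset S\U$ is the graph $\{(\zeta,dw(\zeta),w(\zeta))\}$ of a function $w\in C^{1,1}(S^2)$. For close $\theta_1,\theta_2\in\Lambda$ we have $-m(\theta_1,\theta_2)\le C|\zeta_2-\zeta_1|^2$ and
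\begin{equation}\label{sandwich}
w^s_{\theta_1}(\zeta_2)-m(\theta_1,\theta_2)\le w(\zeta_2)\le w^u_{\theta_1}(\zeta_2)+m(\theta_2,\theta_1).
\end{equation}
In particular, wherever $dw$ is differentiable, the Hessian $W$ of $w$ satisfies $B^s\le W\le B^u$.
\end{proposition}

\begin{proof}
Apply \eqref{mineq} to $(\theta_1,\theta_2)$ and to $(\theta_2,\theta_1)$. Both left sides are nonpositive. Adding the two inequalities gives $|p_2-p_1|\le C|\zeta_2-\zeta_1|$. Substituting back gives
\[
|\beta_2-\beta_1-p_1\cdot(\zeta_2-\zeta_1)|\le C|\zeta_2-\zeta_1|^2
\]
and the bound on $-m$. So $\zeta:\Lambda\to S^2$ is locally injective. By invariance of domain it is a covering, hence a homeomorphism. The two estimates say that $w=\beta\circ(\zeta|_\Lambda)^{-1}$ is $C^{1,1}$ with $dw=p$.

Let $\theta_3$ be the point over $\zeta_2$ on the local strong stable manifold of $\theta_1$. Then $b^+_{\theta_3}=b^+_{\theta_1}$, so Lemma \ref{mlow} gives
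\[
m(\theta_1,\theta_2)=m(\theta_3,\theta_2)\ge w^s_{\theta_1}(\zeta_2)-w(\zeta_2).
\]
This is the first half of \eqref{sandwich}. The second half follows in the same way from the unstable manifold.
\end{proof}

\section{\bf Total curvature of fronts}\label{total}

Fix $T>0$. Let $\chi$ be a smooth function which is supported in $[-T-1,T+1]$, equals $1$ on $[-T,T]$, and is monotone on each side of $0$.

In the next two subsections, $w$ is an arbitrary \emph{smooth} function on $S^2$ such that $(\zeta,dw(\zeta),w(\zeta)+t)$ represents a vector of $S\U$ whenever $|t|\le T+1$. Its graph need not be a front. Let $\gamma_\zeta$ be the geodesic whose initial vector has coordinates $(\zeta,dw,w)$, and let $u=\gamma_\zeta'$. Let $J$ be the Jacobi tensor \eqref{JB} with $W$ the Hessian of $w$. Put
\[
\Omega(t)=\det J'(t)-G(u,u)\det J(t).
\]
By the Gauss equation, $\Omega(t)$ is the pullback of the curvature form of the plane bundle $\theta^\perp\to SX$ under $\zeta\mapsto\gamma_\zeta'(t)$. In $S\U\cong\U\times S^2$ this map is homotopic to a fiber. Hence
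\begin{equation}\label{GB}
\int_{S^2}\Omega(t)=4\pi,\qquad |t|\le T+1 .
\end{equation}

\subsection{Separating saddles}

For $y\in\U$ consider the function $F_y=\beta(y,\cdot)-w$ on $S^2$. A point $\zeta$ is critical for $F_y$ with value $t$ exactly when $y=\gamma_\zeta(t)$. Its Hessian is then $B(t)-W$. So $\det J>0$ at nondegenerate extrema and $\det J<0$ at saddles. The value of a nondegenerate critical point is locally a smooth function $h(y)$, with
\[
\nabla h=u,\qquad \nabla^2h=\kappa:=J'J^{-1}\quad(\text{extended by }\kappa u=0).
\]

Near a saddle $\zeta$ of value $t$, the set $\{F_y<t\}$ consists of two sectors. We call the saddle \emph{separating} if they lie in different components of $\{F_y<t\}$. We call a nondegenerate critical point \emph{active} if it is a local minimum or a separating saddle.

\begin{lemma}\label{tstar}
There is a measurable function $t^*:S^2\to[-T-1,T+1]$ such that the following holds for $|t|\le T+1$.
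\begin{enumerate}
\item If $t<t^*(\zeta)$, then $B(t)-W$ has a positive eigenvalue, and the critical point $\zeta$ of $F_{\gamma_\zeta(t)}$ is active or degenerate.
\item If $t>t^*(\zeta)$, then $B(t)-W$ has a negative eigenvalue, and this critical point is not active.
\end{enumerate}
\end{lemma}

\begin{proof}
Each function $\beta(\cdot,\zeta')$ is $1$-Lipschitz on $\U$. So $F_{\gamma_\zeta(t)}-t$ is nonincreasing in $t$, and the set $\{F_{\gamma_\zeta(t)}<t\}$ grows with $t$. The negative cone of $B(t)-W$ also grows. Hence a nonseparating saddle stays nonseparating for as long as it is a saddle. Let $t^*(\zeta)$ be the infimum of the times in $[-T-1,T+1]$ at which $\zeta$ is a nonseparating saddle or a nondegenerate maximum. Put $t^*(\zeta)=T+1$ if there is no such time. The condition is open in $(\zeta,t)$, so $t^*$ is measurable. The assertions follow because $B$ is strictly decreasing.
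\end{proof}

\subsection{Counting components of sublevel sets}

Give separating saddles the sign $\varepsilon=+1$ and local minima the sign $\varepsilon=-1$. For almost every $y\in\U$ the function $F_y$ is Morse, and we set
\[
V(y)=\sum_{\text{active}}\varepsilon\,\chi(h)\,u,\qquad
\A(y)=\sum_{\text{active}}\varepsilon\,\big(\chi(h)\,\kappa+\chi'(h)\,u\otimes u\big).
\]
Both fields have compact support in $\U$. They are integrable, because the map $\mathcal E(\zeta,t)=\gamma_\zeta(t)$ has Jacobian $|\det J|$ and $\kappa\det J$ is bounded.

\begin{proposition}\label{key}
$\displaystyle\int_\U\langle G,\A\rangle\,dy\ge0$.
\end{proposition}

\begin{proof}
Let $n(y,t)$ be the number of components of $\{F_y<t\}$, and define
\[
\Pi(y)=\int\chi(t)\,n(y,t)\,dt .
\]
We will show that along almost every geodesic, $\Pi$ has first derivative $V$ and second derivative at most $\A$.

\medskip\noindent\emph{Step 1: generic geodesics.} Since $B'<0$, the points of $\mathcal E^{-1}(\U)$ where $\mathcal E$ has corank one form a smooth surface. The points of corank two lie, locally, in the smooth surface $\operatorname{tr}(B-W)=0$. At every singular point which is not a fold, the restriction of $\mathcal E$ to the relevant surface has rank at most one. By the area formula, the images of these points form a set of zero two-dimensional Hausdorff measure. Almost every geodesic misses this set, and is transverse to the immersed surface of fold values.

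Distinct critical points of $F_y$ have distinct gradients $\nabla h=u$, by Lemma \ref{chart}(3). So for almost every $y$ the critical values of $F_y$ are distinct.

Hence almost every geodesic chord $c$ of $\U$ has the following properties, where $F_s=F_{c(s)}$.
\begin{itemize}
\item $F_s$ is Morse except at a discrete set of times. At an exceptional time $s_0$, near each degenerate critical point, the family has the fold normal form $\pm a^2+b^3+\epsilon(s)b+k(s)$, with $\epsilon,k$ smooth and $\epsilon(s_0)=0$.
\item The critical values of $F_s$ are distinct for almost every $s$.
\item $\A(c',c')$ is integrable along $c$.
\end{itemize}
Fix such a chord. The number of critical points of $F_s$ is locally bounded in $s$. If $t$ is a regular value of $F_{s_0}$, then $n(c(s),t)$ is constant for $s$ near $s_0$. By dominated convergence, $\Pi\circ c$ is continuous.

\medskip\noindent\emph{Step 2: upper support functions.} Fix any $s_0$. Form a graph whose vertices $i$ are the local minima of $F_{s_0}$, all of which are nondegenerate. For each saddle $j$, choose an arc through it which joins a local minimum in the component of one sector to a local minimum in the component of the other. Choose it so that $F_{s_0}<h_j$ on the arc, except at the saddle. These arcs are the edges.

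Passing a fold or a maximum does not change the number of components of a sublevel set. So for each regular value $t$, the components of $\{F_{s_0}<t\}$ correspond to the components of the subgraph of vertices and edges with values below $t$. Go through the edges in order of increasing value, and keep an edge if it joins two vertices which are not yet connected. This gives a tree $\mathcal T$. For $s$ near $s_0$, let $h_i(s)$ and $h_j(s)$ be the values of the continued minima and saddles, and put
\[
\bar n(s,t)=\#\{i:h_i(s)<t\}-\#\{j\in\mathcal T:h_j(s)<t\}.
\]
Then $n(c(s_0),t)=\bar n(s_0,t)$ for every regular value $t$. If $F_{s_0}$ is Morse with distinct critical values, the edges of $\mathcal T$ are exactly the separating saddles.

For $s$ near $s_0$, each arc can be perturbed to join the continued minima inside $\{F_s\le h_j(s)\}$. The edges $j\in\mathcal T$ with $h_j(s)<t$ form a forest. Therefore at most $\bar n(s,t)$ components of $\{F_s<t\}$ contain a continued minimum.

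In any other component, the lowest point is a local minimum born at a fold. Let $h_-$ be its value and $h_+$ the value of the saddle born with it. If $t>h_+$, the component would contain points lower than $h_-$, which is impossible. So $t\in(h_-,h_+]$, an interval of length $O(|s-s_0|^{3/2})$. With $\Theta(r)=-\int_r^\infty\chi$, we conclude that
\begin{equation}\label{support}
\Pi(c(s))\le\sum_{j\in\mathcal T}\Theta(h_j(s))-\sum_i\Theta(h_i(s))+O(|s-s_0|^{3/2}),
\end{equation}
with equality at $s_0$. The error term is absent if $F_{s_0}$ is Morse.

\medskip\noindent\emph{Step 3: the second derivative.} On an interval of Morse times, the support functions in \eqref{support} have locally bounded second derivatives. So $\Pi\circ c$ is locally semiconcave there, and the singular part of its second derivative is nonpositive. For almost every $s_0$, the support function has first derivative $\langle V,c'\rangle$ and second derivative $\A(c',c')$ at $s_0$.

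Subtract from $\Pi\circ c$ a second primitive of $\A(c',c')$. The result is continuous, and it is concave between the exceptional times. At each exceptional time it has a differentiable upper support function, by \eqref{support}. It is therefore concave on the whole chord. In the sense of distributions,
\begin{equation}\label{along}
\frac{d}{ds}\langle V,c'\rangle\le\A(c',c').
\end{equation}

\medskip\noindent\emph{Step 4: integration.} Since $G>0$, there is a smooth function $\varphi>0$ on $SX$ with $\int_{S_yX}\varphi\,\theta\otimes\theta\,d\theta=G$. One may take a constant multiple of $(\det G)^{-1/2}\langle G^{-1}\theta,\theta\rangle^{-5/2}$. Let $\dot\varphi$ be its derivative along the geodesic flow. Then $\int_{S_yX}\dot\varphi\,\theta\,d\theta=\operatorname{div}G=0$. Multiply \eqref{along} by $\varphi$, integrate by parts, and integrate over all chords by Santal\'o's formula. We obtain
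\[
0=-\int_{S\U}\langle V,\theta\rangle\,\dot\varphi\le\int_{S\U}\varphi\,\A(\theta,\theta)=\int_\U\langle G,\A\rangle\,dy .\qedhere
\]
\end{proof}

\begin{proposition}\label{smooth}
With $t^*$ as in Lemma \ref{tstar},
\begin{equation}\label{smoothineq}
\int_{S^2}\Big\{\chi(t^*)\det J'(t^*)-\int_0^{t^*}\chi'(t)\,\Omega(t)\,dt\Big\}\le4\pi .
\end{equation}
\end{proposition}

\begin{proof}
At an active critical point, $\varepsilon|\det J|=-\det J$. Change variables by $\mathcal E$ in Proposition \ref{key}. By Lemma \ref{tstar} and \eqref{Gid},
\begin{align*}
0&\ge\int_{S^2}\int_{-T-1}^{t^*}\big\{\chi\,(\det J')'+\chi'\,G(u,u)\det J\big\}\,dt\\
&=\int_{S^2}\Big\{\chi(t^*)\det J'(t^*)-\int_{-T-1}^{t^*}\chi'\,\Omega\,dt\Big\}.
\end{align*}
Finally, $\int_{S^2}\int_{-T-1}^0\chi'\,\Omega\,dt=4\pi$ by \eqref{GB}.
\end{proof}

\subsection{Proof of Theorem D}

Let $\Lambda$ be a front and let $T>0$. Choose $\U$ so large that $\phi^t\Lambda\subset S\U$ for $|t|\le T+1$, and let $w\in C^{1,1}(S^2)$ be given by Proposition \ref{front}. By mollification there are smooth functions $w_k\to w$ in $C^1$, whose second derivatives are uniformly bounded and converge almost everywhere. For large $k$, Proposition \ref{smooth} applies to $w_k$.

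To a $2$-jet we associate the density
\[
j_T=\min_{|t|\le T+1}\det J'(t)-\|G\|_\infty\,E_T .
\]
Here $E_T\ge0$ is the supremum of $\det J(t)$ over the times $t\in[T,T+1]$ with $W\le B(t)$ and the times $t\in[-T-1,-T]$ with $W\ge B(t)$. We put $E_T=0$ if there are no such times. The function $j_T$ is locally bounded and lower semicontinuous in the jet.

The integrand in \eqref{smoothineq} is an average, with nonnegative weights of sum one, of $\det J'(t^*)$ and of values $\Omega(t)$ with $|t|\ge T$ and $t$ strictly between $0$ and $t^*$. By Lemma \ref{tstar}, at such a time either $\det J(t)\le0$ or $t$ is one of the times in the definition of $E_T$. Since $G>0$, the integrand is at least $j_T$. By Fatou's lemma, $\int_{S^2}j_T\le4\pi$ for the jets of $w$ itself.

For these jets, $B^s\le W\le B^u$ almost everywhere. Parts (1) and (2) of Lemma \ref{jac} then give
\[
\int_\Lambda\inf_{t\in\R}|\det J'(t)|\le4\pi+\|G\|_\infty\,e^{-2T}\int_\Lambda|\det J(0)| .
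\]
The last integral is finite, and it does not depend on $T$ or $\U$. Letting $T\to\infty$ proves Theorem D.\qed

\medskip
By dominated convergence, the same approximation shows that \eqref{GB} holds for every front.

\section{\bf Motion of the focal points}\label{focal}

Let $M_0$, $M$ and $\Phi$ be as in Theorem B. We scale both metrics by the same factor so that $K\le-1$ on $M$. Let $X_0$ be the universal cover of $M_0$, with distance $d_0$. By Klingenberg's theorem \cite{Kli}, $M_0$ has no conjugate points, so all geodesics of $X_0$ are minimizing. The spaces $SX_0$ and $SX$ are simply connected. Hence $\Phi$ lifts to an equivariant conjugacy $\Phi:SX_0\to SX$, which is uniformly continuous and has a uniformly continuous inverse. Let $\lambda_0$ and $\lambda$ be the Liouville probability measures on $SM_0$ and $SM$.

\begin{lemma}\label{transfer}
Let $v_1,v_2\in SX_0$ with $\gamma_{\Phi v_1}(+\infty)\ne\gamma_{\Phi v_2}(-\infty)$. For all $r_1,r_2\ge0$,
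\[
m(\Phi v_1,\Phi v_2)\le d_0\big(\gamma_{v_1}(r_1),\gamma_{v_2}(-r_2)\big)-r_1-r_2 .
\]
\end{lemma}

\begin{proof}
Let $\sigma$ be the geodesic from $\gamma_{\Phi v_2}(-\infty)$ to $\gamma_{\Phi v_1}(+\infty)$. Put $a_1=-b^+_{\Phi v_1}(\sigma(0))$ and $a_2=b^-_{\Phi v_2}(\sigma(0))$, so that $m(\Phi v_1,\Phi v_2)=a_2-a_1$. The distance from $\sigma'(t)$ to $\phi^{t+a_i}\Phi v_i$ tends to zero, as $t\to+\infty$ for $i=1$ and as $t\to-\infty$ for $i=2$. By uniform continuity, the same holds for $\phi^tz$ and $\phi^{t+a_i}v_i$, where $z=\Phi^{-1}\sigma'(0)$. Since $\gamma_z$ is minimizing, as $t\to+\infty$ we get
\[
2t\le(t-a_2-r_2)+d_0\big(\gamma_{v_2}(-r_2),\gamma_{v_1}(r_1)\big)+(t+a_1-r_1)+o(1).\qedhere
\]
\end{proof}

Take $r_1=r_2=1$ and apply Toponogov's hinge comparison in $X_0$. For close $v_1,v_2\in S_xX_0$ this gives
\begin{equation}\label{corner}
m(\Phi v_1,\Phi v_2)\le-c\,|v_1-v_2|^2
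\end{equation}
with $c>0$. So $\Lambda_x=\Phi(S_xX_0)$ is a front. Choose $\U$ with $\Lambda_x\subset S\U$, and let $w_x$ be the function of Proposition \ref{front}. Let $v_x:S^2\to S_xX_0$ be the inverse of $\zeta\circ\Phi$. By \eqref{corner} and Proposition \ref{front}, the homeomorphism $v_x$ is Lipschitz.

We call $v\in S_xX_0$ \emph{good} if $dw_x$ and $v_x$ are differentiable at $\zeta(\Phi v)$ and $dv_x$ is invertible there. This is equivalent to the differentiability of $\Phi|_{S_xX_0}$ at $v$, so it is a Borel condition which does not depend on $\U$. By Rademacher's theorem and the area formula, almost every vector of each sphere $S_xX_0$ is good. At a good vector, \eqref{sandwich} and \eqref{corner} give
\[
B^s<W<B^u .
\]

For good $v$, let $J_v(t)=J(t)\circ(dv_x)^{-1}$, a Jacobi tensor along $\gamma_{\Phi v}$ defined on the Euclidean plane $v^\perp$. Let $t_1(v)\le t_2(v)$ be its focal times. Let $e_1,e_2\in v^\perp$ be a focal basis of unit vectors, chosen orthonormal if $t_1=t_2$. Define
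\[
\rho_i=|J_v'(t_i)e_i|^{-2},\qquad \rho=\frac{\rho_1+\rho_2}{2},\qquad \tau=\frac{t_1+t_2}{2},\qquad j=\inf_{t\in\R}|\det J_v'(t)| .
\]
The functions $\rho$, $\tau$ and $j$ are measurable and descend to $SM_0$. Since $|e_1\wedge e_2|\le1$, Lemma \ref{jac}(3) gives
\begin{equation}\label{jrho}
j\ \ge\ \frac{1}{\sqrt{\rho_1\rho_2}}\cosh^2\Big(\frac{t_2-t_1}{2}\Big)\ \ge\ \frac1\rho\cosh^2\Big(\frac{t_2-t_1}{2}\Big).
\end{equation}
Theorem D and the area formula give $\int_{S_xX_0}j\,dv\le4\pi$ for every $x$. Hence
\begin{equation}\label{jint}
\int j\,d\lambda_0\le1 .
\end{equation}

\begin{lemma}\label{speed}
For every $s>0$ and almost every $v$,
\[
s+\tau(\phi^sv)-\tau(v)\ge\int_0^s\rho(\phi^rv)\,dr .
\]
\end{lemma}

\begin{proof}
Suppose that $v$ and $\phi^\epsilon v$ are good, where $\epsilon>0$. Let $x$ and $x'$ be their footpoints, and choose $\U$ with $\Lambda_x\cup\Lambda_{x'}\subset S\U$. The vectors $\Phi v$ and $\Phi\phi^\epsilon v$ have the same coordinates $(\zeta_0,p_0)$. Let $W_0$ and $W_\epsilon$ be the Hessians of $w_x$ and $w_{x'}$ at $\zeta_0$.

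Moving $\theta_1$ along the flow adds the same amount to $m(\theta_1,\theta_2)$ and to $\beta_1$. So the last assertion of Lemma \ref{mlow} applies to the points of $\Lambda_{x'}$ and $\Lambda_x$ over any $\zeta$ near $\zeta_0$. Combining it with Lemma \ref{transfer} for $r_1=0$, $r_2=1$, we get
\[
w_{x'}(\zeta)-w_x(\zeta)\le m\big(\Phi v_{x'}(\zeta),\Phi v_x(\zeta)\big)\le f_\epsilon(v_x(\zeta)),
\]
where $f_\epsilon(z)=d_0(x',\gamma_z(-1))-1$ for $z\in S_xX_0$. At $\zeta_0$ both ends equal $\epsilon$. The function $f_\epsilon$ attains its maximum at $v$. It is smooth in $(\epsilon,z)$ near $(0,v)$, with $f_0=0$ and $\partial_\epsilon f_\epsilon|_{\epsilon=0}=\langle v,z\rangle$. So its Hessian at $v$ is $-\epsilon I+O(\epsilon^2)$. With $P=(dv_x)^Tdv_x$, we conclude that
\begin{equation}\label{Wdec}
W_\epsilon\le W_0\quad\text{for all }\epsilon>0,\qquad W_\epsilon\le W_0-\epsilon(1-O(\epsilon))P\quad\text{as }\epsilon\to0 .
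\end{equation}

Measure time along $\gamma_{\Phi v}$ from $\Phi v$. The focal times of $W_\epsilon$ are then $\epsilon+t_i(\phi^\epsilon v)$. Focal times are the zeros of the eigenvalues of $B(t)-W$, so they increase when $W$ decreases. By \eqref{JB}, $B'=-N^TN$, and $Ne=J'(t_i)e$ for $e\in\ker J(t_i)$. Hence replacing $W_0$ by $W_0-\epsilon P$ moves a simple focal time $t_i$ by $\epsilon\rho_i+o(\epsilon)$. A double focal time moves, to first order, by $\epsilon$ times the eigenvalues of $P$ relative to $N^TN$, which are again $\rho_1$ and $\rho_2$. Thus
\[
\epsilon+\tau(\phi^\epsilon v)-\tau(v)\ge\epsilon\rho(v)+o(\epsilon).
\]

For almost every $v$, the vectors $v$, $\phi^sv$ and almost all $\phi^rv$ are good. On the set of good times, the function $r\mapsto r+\tau(\phi^rv)$ is nondecreasing by \eqref{Wdec}, and its lower right derivative is at least $\rho(\phi^rv)$. The increment of a monotone function is at least the integral of its derivative. The lemma follows.
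\end{proof}

\begin{proposition}\label{umbilic}
There is a constant $\tau_0$ such that, for almost every $v$, we have $J_v(\tau_0)=0$ and $J_v'(\tau_0)$ is an isometry.
\end{proposition}

\begin{proof}
Let $\tau_k$ be the truncation of $\tau$ to $[-k,k]$. The function $\tau_k\circ\phi^s-\tau_k$ has integral zero, and it is at least $-s$ by Lemma \ref{speed}. By Fatou's lemma,
\begin{equation}\label{cob}
\int(\tau\circ\phi^s-\tau)\,d\lambda_0\le0 .
\end{equation}
Lemma \ref{speed} now gives $\int\rho\,d\lambda_0\le1$. By \eqref{jrho}, \eqref{jint} and the Cauchy-Schwarz inequality,
\[
1\le\int\cosh\Big(\frac{t_2-t_1}{2}\Big)d\lambda_0\le\int\sqrt{j\rho}\,d\lambda_0\le\Big(\int j\,d\lambda_0\int\rho\,d\lambda_0\Big)^{1/2}\le1 .
\]
So equality holds throughout. It follows that $t_1=t_2$ and $j=\rho=1$ almost everywhere. By \eqref{jrho}, also $\rho_1=\rho_2=1$. This means that $J_v(\tau(v))=0$ and that $J_v'(\tau(v))$ is an isometry.

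Since $\rho=1$, Lemma \ref{speed} says that $\tau\circ\phi^s\ge\tau$. By \eqref{cob}, $\tau$ is invariant. The measure $\lambda_0$ is ergodic by Anosov's theorem, so $\tau$ is constant almost everywhere.
\end{proof}

\section{\bf Rigidity of conjugacies}\label{conj}

Replace $\Phi$ by $\phi^{\tau_0}\circ\Phi$, so that $\tau_0=0$. Proposition \ref{umbilic} says that the footpoint of $\Phi v$ has zero derivative almost everywhere on almost every sphere. This does not yet make it constant, since a null set of $S_xX_0$ might correspond to a set of positive area in $\Lambda_x$. We now exclude this.

We use the absolute continuity of the weak stable foliation of a smooth Anosov flow (cf.~\cite{Br}), in the following form. \emph{A Borel subset of a $C^1$ transversal has zero area if and only if the union of the weak stable leaves through it has zero Liouville measure.} The same holds for the weak unstable foliation.

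The spheres $S_xX_0$ are transversals to both foliations \cite{Kli}. A front is covered, up to a set of zero area, by countably many $C^1$ surfaces with the same tangent planes almost everywhere. So the statement also applies to the part of a front where $\det(W-B^s)\ne0$. Its unstable version applies to the part where $\det(B^u-W)\ne0$.

\begin{lemma}\label{ac}
Let $Z_x\subset S^2$ be the set of $\zeta$ for which $v_x(\zeta)$ is not good. At almost every point of $Z_x$ we have $\det(W-B^s)=\det(B^u-W)=0$.
\end{lemma}

\begin{proof}
We first show that $\Phi_*\lambda_0=\lambda$. In each of the two flows, the vectors whose forward orbits equidistribute to the Liouville measure form a union of weak stable leaves of full measure. So almost every $v\in S_xX_0$ equidistributes to $\lambda_0$. At good vectors $W>B^s$, and $v_x$ maps null sets to null sets. Hence, for almost every $v\in S_xX_0$, the vector $\Phi v$ equidistributes to $\lambda$. One vector with both properties gives $\Phi_*\lambda_0=\lambda$.

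Now let $A\subset Z_x$ be a compact set on which $W$ exists and $\det(W-B^s)\neq0$. The set $v_x(A)$ is null in $S_xX_0$, so the union of the weak stable leaves through it is null. The map $\Phi$ preserves weak stable leaves and null sets. So the union of the weak stable leaves through $\Phi(v_x(A))$ is null, and $A$ has zero area. The unstable foliation gives the other assertion.
\end{proof}

\begin{proof}[Proof of Theorem B]
For almost every $x$, the conclusion of Proposition \ref{umbilic} holds at almost every vector of $S_xX_0$. Fix such an $x$. Almost everywhere on $S^2\setminus Z_x$ we have $J(0)=0$ and $\det J'(0)=|\det dv_x|$. By the area formula,
\[
\int_{S^2\setminus Z_x}\Omega(0)=\operatorname{Area}(S_xX_0)=4\pi .
\]
Comparing with \eqref{GB}, we get $\int_{Z_x}\Omega(0)=0$.

By Lemma \ref{ac}, at almost every point of $Z_x$ both $W-B^s$ and $B^u-W$ have a nontrivial kernel. The form $B(0)-W$ is positive on the first kernel and negative on the second. Hence $\det J(0)<0$. Since $\det J'(0)\ge0$ by Lemma \ref{jac}(1), and $G>0$, we have $\Omega(0)>0$ there. So $Z_x$ has zero area.

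The footpoint map on $\Lambda_x$ is a Lipschitz function of $\zeta$, and its derivative $J(0)$ now vanishes almost everywhere. So it is constant. By continuity, for \emph{every} $x\in X_0$ there is a point $f(x)\in X$ with $\Phi(S_xX_0)\subset S_{f(x)}X$.

Since $\Phi$ is a conjugacy, $f(\gamma_v(t))=\gamma_{\Phi v}(t)$ for all $v$ and $t$. Geodesics are minimizing in both $X_0$ and $X$, so $f$ preserves distances. It is onto because $\Phi$ is. Hence $f$ is an isometry and $\Phi=df$. It is equivariant, so it descends to an isometry $M_0\to M$. Undoing the time shift completes the proof.
\end{proof}

\section{\bf The marked length spectrum and the Patterson-Sullivan measure}\label{mls}

\begin{proof}[Proof of Theorem A]
We use the following standard consequence of the Morse lemma and the Liv\v sic theorem (cf.~\cite{Ha1,Ot2}). If $\iota$ preserves the marked length spectra of two closed negatively curved manifolds, then there is an $\iota$-equivariant homeomorphism $\Phi:SX_0\to SX$ which conjugates the geodesic flows. The proof of Theorem B gives $\Phi=\phi^\tau\circ df$, where $f:X_0\to X$ is an $\iota$-equivariant isometry. It descends to an isometry which induces $\iota$.
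\end{proof}

\begin{proof}[Proof of Theorem C]
The reduction to Theorem A is classical (cf.~\cite{Le}), and we recall it. Identify the two groups and the two ideal boundaries by $\iota$. Let $\mu_0$ and $\mu$ be the Patterson-Sullivan measures at base points $x\in X_0$ and $y\in X$, and let $h_0$ and $h$ be the topological entropies. Both measures have full support and no atoms. In terms of the Gromov products, the measures
\[
e^{2h_0(\xi|\eta)_x}d\mu_0(\xi)\,d\mu_0(\eta)\qquad\text{and}\qquad e^{2h(\xi|\eta)_y}d\mu(\xi)\,d\mu(\eta)
\]
on pairs of distinct boundary points are invariant under the group. They are ergodic, because the measures of maximal entropy are ergodic \cite{Kn,LWW}.

Suppose that $\mu_0$ and $\mu$ are not mutually singular. Then neither are the two measures above, so these are proportional. Hence $\mu_0=\psi\mu$ for some density $\psi$, and
\[
\psi(\xi)\psi(\eta)=C\,e^{2h(\xi|\eta)_y-2h_0(\xi|\eta)_x}
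\]
almost everywhere. By Fubini's theorem, $\psi$ agrees almost everywhere with a positive continuous function, which we again call $\psi$.

For a group element $\alpha$ we therefore have
\[
\frac{d\alpha_*\mu_0}{d\mu_0}(\xi)=\frac{\psi(\alpha^{-1}\xi)}{\psi(\xi)}\cdot\frac{d\alpha_*\mu}{d\mu}(\xi)
\]
at every $\xi$, where both derivatives are the continuous functions given by the Busemann densities. At the attracting fixed point of $\alpha$, this reads $e^{h_0\ell_{M_0}(\alpha)}=e^{h\ell_M(\alpha)}$. So the marked length spectra are proportional. After scaling one metric, Theorem A applies.
\end{proof}

\end{document}
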